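\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\e}{\epsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\rate}{\mathcal R}
\newcommand{\dist}{\operatorname{dist}}

\title{A universal Strassen law at the KPZ scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

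\begin{abstract}
We prove the functional law of the iterated logarithm for the KPZ equation at large times, with fixed nonlinearity. This solves a problem posed by Parekh. After division by $T^{1/3}(\log\log T)^{2/3}$, the cluster points of the solution are the variational solutions of $\partial_tH=\frac12(\partial_xH)^2+\rho$, where $\rho\ge0$ is carried by curves and ranges over a ball of $L^{3/2}_t\ell^{3/2}_x$. The result holds for the whole solution operator, and we deduce it for flat, Brownian and narrow wedge data. The proof uses comparison principles and the invariance of Brownian motion in place of integrability. It gives the same limit set for an infinite-dimensional family of interacting diffusions for which no exact solution is known.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Strassen's theorem \cite{Str} lists the shapes that a Brownian motion $B$ approaches infinitely often: the cluster points of $(2T\log\log T)^{-1/2}B(T\,\cdot)$ form the unit ball of the Cameron--Martin space. Parekh \cite{Par} proved a nonlinear analogue for singular SPDEs, in particular for the KPZ equation
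\begin{equation}\label{kpz}
\partial_th=\tfrac12\partial_x^2h+\tfrac12(\partial_xh)^2+\xi .
\end{equation}
His limit set is obtained by replacing the white noise $\xi$ with the elements of a ball in $L^2$. In that theorem the strength of the nonlinearity is tuned with the scale, which keeps the solution in the weak-noise regime. A fixed equation observed for a long time $T$ behaves differently. Its fluctuations have order $T^{1/3}$, and Das and Ghosal \cite{DG} showed, for narrow wedge data at one spatial point, that the peaks are larger by a factor $(\log\log T)^{2/3}$. The functional form of this law is posed as an open problem in \cite{Par}, in the discussion following Theorem 1.4.

In this paper we solve that problem and show that the answer is universal. We prove one abstract result, Theorem \ref{main}, and apply it to the KPZ equation (Theorem \ref{thmkpz}) and to a class of interacting diffusions that are not expected to be integrable (Theorem \ref{thmchain}).

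We begin with the limit objects. A \emph{path} is a continuous real function on a compact subinterval of $[0,\infty)$. A \emph{forcing} is a Borel function $\rho:[0,\infty)\times\R\to[0,\infty)$ that vanishes outside the graphs of countably many $H^1$ paths. Its cost is
\[
I(\rho):=c_*\int_0^\infty\sum_{x\in\R}\rho(t,x)^{3/2}\,dt,\qquad c_*:=\frac{4\sqrt2}{3}.
\]
For $s<t$ we set
\[
D_\rho(s,x;t,y):=\sup_\gamma\int_s^t\Big(\rho(r,\gamma(r))-\tfrac12\dot\gamma(r)^2\Big)dr,\qquad
S^\rho_{s,t}f(y):=\sup_x\big[f(x)+D_\rho(s,x;t,y)\big],
\]
where $\gamma$ ranges over $H^1$ paths from $(s,x)$ to $(t,y)$, and we let $S^\rho_{s,s}$ be the identity. Thus $S^\rho$ is the variational solution operator of $\partial_tH=\frac12(\partial_xH)^2+\rho$. Up to normalization, $D_\rho$ and $I$ are the planted metrics and the rate function found by Das, Dauvergne and Vir\'ag \cite{DDV} for the directed landscape \cite{DOV}.

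Next we describe the models. Time runs over $\T=[0,\infty)$ or $\T=\N_0$, and $\xi$ is a white noise on $\T\times\R$. Fix $\beta,\delta_0>0$. Let $\cC$ be the set of continuous $f:\R\to\R$ with $\limsup_{|x|\to\infty}f(x)/|x|<\delta_0$, and write
\[
f\oplus g:=\beta^{-1}\log(e^{\beta f}+e^{\beta g}).
\]
Throughout, $B$ is a two-sided standard Brownian motion independent of $\xi$.

\begin{defn}\label{model}
A \emph{growth model} is a family of random maps $S_{s,t}:\cC\to\cC$, for $s\le t$ in $\T$, with the following properties.
\begin{enumerate}
\item[(H1)] \emph{Flow.} Almost surely $S_{s,s}$ is the identity, $S_{t,t'}S_{s,t}=S_{s,t'}$, the maps commute with addition of constants, and $S_{s,t}f(x)$ is continuous in $(s,t,x)$. The map $S_{s,t}$ depends measurably on $f$ and on the noise in $(s,t]\times\R$, and it is covariant under space-time translations.

\item[(H2)] \emph{Comparison.} Almost surely, for all $s\le t$ and $f,g,k\in\cC$: (a) if $f\le g\oplus k$, then $S_{s,t}f\le S_{s,t}g\oplus S_{s,t}k$; (b) if $f-g$ is nondecreasing, then so is $S_{s,t}f-S_{s,t}g$.

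\item[(H3)] \emph{Locality.} There is $w>0$ with the following property. Let $S'$ be driven by a white noise that equals $\xi$ on $(s,t]\times[x-r-w,x+r+w]$, and let $f,g,k\in\cC$ be Lipschitz. Almost surely, if
\[
S_{s,t'}f(y)\le (S'_{s,t'}g\oplus S'_{s,t'}k)(y)
\]
holds both on $\{t'=s,\ |y-x|\le r+w\}$ and on $\{s\le t'\le t,\ r\le|y-x|\le r+w\}$, then it holds on $\{t'=t,\ |y-x|\le r\}$.

\item[(H4)] \emph{Brownian invariance.} There is $\delta\in(0,\delta_0/2)$ such that for $|\theta|\le\delta$ the function $h^\theta(t,\cdot):=S_{0,t}(B+\theta\,\cdot)$ has the increments of a Brownian motion with drift $\theta$. Moreover $\E h^\theta(t,0)=tv(\theta)$, where $v\in C^2$, $v(0)=v'(0)=0$ and $\kappa:=v''(0)>0$.

\item[(H5)] \emph{Integrability.} There is $\lambda_0>0$ such that for every $r$ and both signs,
\[
\E\exp\Big(\lambda_0\sup_{t\le r,\,|x|\le r}\big|S_{0,t}(B\pm\delta|\cdot|)(x)\big|\Big)<\infty .
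\]
\end{enumerate}
\end{defn}

The conditions $v(0)=v'(0)=0$ only fix a moving frame. Put $L=\log\log T$ and
\begin{equation}\label{scales}
\e:=\Big(\frac L{\kappa T}\Big)^{1/3},\qquad X:=(\kappa T)^{2/3}L^{1/3},\qquad Y:=\e X=(\kappa T)^{1/3}L^{2/3}.
\end{equation}
These are the units of slope, space and height. With $[t]$ the largest element of $\T$ not exceeding $t$, define
\[
S^T_{s,t}f(x):=Y^{-1}\,S_{[Ts],[Tt]}\big(Yf(\cdot/X)\big)(Xx),\qquad B^T(x):=Y^{-1}B(Xx).
\]
We say that $S^{T_n}\to S^\rho$ if $S^{T_n}_{s,t}f_n(x)\to S^\rho_{s,t}f(x)$ locally uniformly in $(s,t,x)$, $0\le s\le t$, whenever the continuous functions $f_n$ converge to $f$ locally uniformly and $\sup_{n,x}|f_n(x)|/(1+|x|)<\infty$. Our main result is the following.

\begin{thm}\label{main}
For any growth model, almost surely, every sequence $T_n\to\infty$ has a subsequence along which $(B^T,S^T)$ converges, the first coordinate locally uniformly. The set of limits is
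\[
\Big\{(g,S^\rho):\ g(0)=0,\quad \tfrac12\textstyle\int_\R\dot g^2+I(\rho)\le1\Big\}.
\]
In particular, the cluster points of $S^T$ are exactly the flows $S^\rho$ with $I(\rho)\le1$.
\end{thm}

\begin{cor}\label{data}
Let $h(t,\cdot)=S_{0,t}h_0$ and $H_T(t,x)=Y^{-1}h([Tt],Xx)$. Almost surely, in each case below, $H_T$ is relatively compact as $T\to\infty$ for locally uniform convergence, with the stated cluster set.
\begin{enumerate}
\item If $h_0(x)=o(\sqrt{|x|\log\log|x|})$, the cluster set on $t\ge0$ is $\{S^\rho_{0,\cdot}0: I(\rho)\le1\}$.
\item If $h_0=B$, the cluster set on $t\ge0$ is $\{S^\rho_{0,\cdot}g: g(0)=0,\ \frac12\int\dot g^2+I(\rho)\le1\}$.
\item If $h_0(x)\le C-c|x|$ for some $c>0$, the cluster set on $t>0$ is $\{D_\rho(0,0;\cdot): I(\rho)\le1\}$.
\end{enumerate}
The null set does not depend on $h_0\in\cC$. Moreover $\limsup_TH_T(1,0)$ equals $(9/32)^{1/3}$ in cases (1) and (3), and $(9/8)^{1/3}$ in case (2).
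\end{cor}

Both statements are proved in Section \ref{s:strassen}. The first application answers the question from \cite{Par}, whose equation is \eqref{kpz} after a linear change of variables.

\begin{thm}\label{thmkpz}
The Hopf--Cole solution of \eqref{kpz}, shifted by $t/24$, is a growth model with $\kappa=1$. In particular, if $h(0,\cdot)=0$, then almost surely the cluster points as $T\to\infty$ of
\[
\frac{h\big(Tt,\,T^{2/3}(\log\log T)^{1/3}x\big)+Tt/24}{T^{1/3}(\log\log T)^{2/3}}
\]
in $C([0,\infty)\times\R)$ are exactly the functions $S^\rho_{0,t}0(x)$ with $I(\rho)\le1$. For Brownian and narrow wedge data the cluster sets are those of Corollary \ref{data} (2) and (3).
\end{thm}

So at large times the $L^2$ ball of \cite{Par} is replaced by a ball in $L^{3/2}_t\ell^{3/2}_x$, the forcing becomes nonnegative and concentrates on curves, and the viscosity disappears.

The second application concerns the chain of diffusions
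\begin{equation}\label{chain}
dh_n(x)=F\big(h_{n-1}(x)-h_n(x)\big)\,dx+dW_n(x),\qquad n\ge1,\ x\in\R,
\end{equation}
where the $W_n$ are independent Brownian motions and
\begin{equation}\label{Fcond}
F\in C^2(\R),\qquad F(-\infty)=0,\qquad F''\ge\beta F'>0 .
\end{equation}
We select the solution with $h_n-W_n\to-\infty$ as $x\to-\infty$. The choice $F(u)=e^u$ gives the O'Connell--Yor polymer \cite{OY}. Other choices, such as $F(u)=e^u+e^{2u}$, have no known exact solution. For $\theta>0$ let $\mu,\sigma^2,\kappa$ be the mean, variance and third central moment of the probability measure
\[
\nu_\theta(du)\ \propto\ \exp\Big(-\theta u-\int_{-\infty}^{-u}F\Big)du .
\]

\begin{thm}\label{thmchain}
Assume \eqref{Fcond} and fix $\theta>0$. Then $\kappa>0$, and
\[
h(n,x):=h_n(x+\sigma^2n)-\theta(x+\sigma^2n)-\mu n
\]
defines a growth model with $v''(0)=\kappa$. Hence Theorem \ref{main} and Corollary \ref{data} hold for it. For example, if $h_0(x)=\theta x$, then almost surely
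\[
\limsup_{n\to\infty}\frac{h_n(\sigma^2n)-(\mu+\theta\sigma^2)n}{(\kappa n)^{1/3}(\log\log n)^{2/3}}=\Big(\frac9{32}\Big)^{1/3}.
\]
\end{thm}

Laws of the iterated logarithm at a single point are known for exponential last passage percolation \cite{Led,BGHK,BBBK}, the narrow wedge KPZ equation \cite{DG}, and the KPZ fixed point \cite{DGL}. Their proofs rest on tail estimates that come from integrability. Our constants agree with those of \cite{DG,DGL}. For the chain \eqref{chain} in equilibrium, under a slightly stronger assumption than \eqref{Fcond}, Landon, Noack and Sosoe \cite{LNS} found the order of the variance, and Landon and Sosoe \cite{LS} bounded the upper tail. We know of no earlier functional law of the iterated logarithm at the KPZ scale, and of no earlier law of the iterated logarithm for a non-exponential chain, even at one point.

Theorem \ref{main} is deduced from a large deviation principle for the flow $S^T$, Theorem \ref{ldp}. Related upper-tail principles are known for TASEP \cite{QT}, for finitely many values of the KPZ equation \cite{LT}, and for the directed landscape \cite{DDV}. From \cite{DDV} we borrow the strategy of bounding the rate along disjoint paths and planting along chords. Appendix \ref{app} reproves the part of their deterministic theory that we need. Their starting point is an exact metric with Tracy--Widom tails, and a general growth model provides neither. Our main task is to construct the metric, and to find its sharp one-point rate, from the stationary solutions alone. The quantitative input is an identity of the type discovered by Rains \cite{Rai} and by Emrah, Janjigian and Sepp\"al\"ainen \cite{EJS}, and used for chains in \cite{LNS,LS}. We derive it directly from the axioms.

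Downward deviations are expected to have the smaller size $T^{1/3}(\log\log T)^{1/3}$, as proved in \cite{DG} for the narrow wedge. They vanish in our scaling, and we do not study their functional form.

\medskip
\noindent\textbf{Organization.} Section \ref{s:proofs} proves Theorem \ref{main} and Corollary \ref{data}. Section \ref{s:ex} verifies the axioms in the two examples. Appendix \ref{app} contains the deterministic facts about directed metrics.

\medskip
\noindent\textbf{Notation and conventions.} We write $p=(s,x)$, $q=(t,y)$, $u=(p;q)$ and $\tau=t-s$. A pair $u$ with $\tau>0$ is called a \emph{chord}, and $d(u):=-(y-x)^2/(2\tau)$. We set $b:=\beta^{-1}\log2$ and denote the $L^\ell(\P)$ norm by $\|\cdot\|_\ell$. Constants $C,c$ may change from line to line.

\section{Proofs of main theorems}\label{s:proofs}

\subsection{Stationary solutions}

We first record three consequences of (H2a), writing $S$ for $S_{s,t}$. Taking $k=g-N$ and $N\to\infty$ shows that $S$ is monotone. Next,
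\begin{equation}\label{max}
S(f\vee g)\le (Sf\vee Sg)+b .
\end{equation}
Finally, if $f_n\to f$ locally uniformly and $f_n,f\le B+\delta|\cdot|$, then $Sf_n\to Sf$ pointwise. Indeed, for fixed $A$ and large $n$ we have $f_n\le(f+A^{-1})\oplus(B+2\delta|\cdot|-\delta A)$, and the same with $f_n$ and $f$ exchanged.

By monotonicity we may decrease $\delta$ so that $8\delta\le\lambda_0$ and $0\le v''\le2\kappa$ on $[-\delta,\delta]$. Let
\[
\phi^{\theta,\theta'}(x):=B(x)+\theta x\mathbf 1_{x<0}+\theta'x\mathbf 1_{x>0},\qquad \phi^\theta:=\phi^{\theta,\theta},\qquad h^{\theta,\theta'}(t,\cdot):=S_{0,t}\phi^{\theta,\theta'}.
\]
The next formula also appears in the physics of ballistic transport \cite{DM}.

\begin{lem}\label{ejs}
For $\theta,\theta'\in[-\delta,\delta]$,
\[
\log\E\exp\big((\theta-\theta')h^{\theta,\theta'}(t,y)\big)=\int_{\theta'}^\theta\big(\zeta y+tv(\zeta)\big)\,d\zeta .
\]
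\end{lem}

\begin{proof}
Fix $t,y$, call the expectation $\Phi(\theta,\theta')$, and put $\Delta_xf:=S_{0,t}f(x+y)-f(x)$. For $\theta_0,\theta_1,\theta_2\in[-\delta,\delta]$ and $A>0$ let
\[
\mathcal E(f):=\exp\big((\theta_1-\theta_0)(f(0)-f(-A))+(\theta_2-\theta_0)(f(A)-f(0))\big).
\]
By (H4), $\mathcal E(h^{\theta_0}(t,y+\cdot))$ and $\mathcal E(\phi^{\theta_0})$ have the same expectation. By the Cameron--Martin theorem, weighting by $\mathcal E(\phi^{\theta_0})$ turns $\phi^{\theta_0}$ into a Brownian motion $f^A$ with drift $\theta_1$ on $(-A,0)$, drift $\theta_2$ on $(0,A)$, and drift $\theta_0$ elsewhere. Therefore
\begin{equation}\label{cyc}
1=\E\exp\big((\theta_0-\theta_1)\Delta_{-A}f^A+(\theta_1-\theta_2)\Delta_0f^A+(\theta_2-\theta_0)\Delta_Af^A\big).
\end{equation}

Each $\Delta_xf^A$ lies between two variables distributed as $S_{0,t}(B\pm\delta|\cdot|)(y)$. By (H5) and H\"older's inequality, the integrand is bounded in $L^{4/3}$ uniformly in $A$. For $x\in\{-A,0,A\}$, let $f^{A,x}$ be the profile that agrees with $f^A$ near $x$ and has no other change of drift. The continuity property above and translation covariance give $\Delta_xf^A-\Delta_xf^{A,x}\to0$ in probability as $A\to\infty$. The three variables $\Delta_xf^{A,x}$ are translates, by $-A$, $0$ and $A$, of three fixed functions of the white noises $(dB,\xi)$. They are therefore asymptotically independent, and \eqref{cyc} yields
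\[
\Phi(\theta_0,\theta_1)\,\Phi(\theta_1,\theta_2)\,\Phi(\theta_2,\theta_0)=1 .
\]
Since $\Phi(\theta,\theta)=1$, we get $\log\Phi(\theta,\theta')=\Psi(\theta)-\Psi(\theta')$ for some function $\Psi$. Divide by $\theta-\theta'$ and let $\theta\to\theta'$. By continuity and (H5), $\Psi'(\theta')=\E h^{\theta'}(t,y)=\theta'y+tv(\theta')$.
\end{proof}

The following bound adapts the comparison arguments of \cite{EJS,LS}.

\begin{lem}\label{mom}
There is $C$ such that for $|\theta|\le\delta/2$, $t\in\T$, $y\in\R$ and $\ell\ge1$,
\[
\big\|h^\theta(t,y)-\theta y-tv(\theta)\big\|_\ell\le C\big(\ell^{1/2}|y+tv'(\theta)|^{1/2}+\ell^{2/3}t^{1/3}+\ell\big).
\]
\end{lem}

\begin{proof}
Spatial increments are Gaussian, so we may assume $y=-tv'(\theta)$ and $t>0$. Put $g(\zeta)=\zeta y+tv(\zeta)$ and $\bar h=h^\theta(t,y)-g(\theta)$. Then $0\le g(\zeta)-g(\theta)\le\kappa t(\zeta-\theta)^2$. Let $0<\lambda\le\delta/4$ and $r\ge10\kappa t\lambda^2$.

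Since $\phi^\theta=\phi^{\theta,\theta-\lambda}\vee\phi^{\theta+\lambda,\theta}$, Lemma \ref{ejs} and \eqref{max} give $\E e^{\lambda\bar h}\le2e^{\lambda b+\kappa t\lambda^3/3}$. Hence $\P(\bar h\ge r+b)\le2e^{-\lambda r/2}$.

For the lower tail, let $y'=y-r/\lambda$. Let $h_0,h_1,h_2$ be the values at $(t,y')$ of $h^\theta$, $h^{\theta,\theta+\lambda}$ and $h^{\theta+2\lambda,\theta+\lambda}$, each minus $\theta y'+tv(\theta)$. Lemma \ref{ejs} gives
\[
\E e^{-\lambda h_1}\le e^{\lambda r/2},\qquad \E e^{\lambda h_2}\le e^{-3\lambda r/2+7\kappa t\lambda^3/3}\le e^{-5\lambda r/4}.
\]
So $h_1>-r>h_2+b$ outside an event of probability $Ce^{-\lambda r/4}$. Since $\phi^{\theta,\theta+\lambda}\le\phi^\theta\vee\phi^{\theta+2\lambda,\theta+\lambda}$, we have $h_1\le(h_0\vee h_2)+b$. Thus $h_0>-r-b$ outside that event. Finally $\bar h-h_0$ is a centered Gaussian of variance $r/\lambda$, so it is below $-r$ with probability at most $e^{-\lambda r/2}$.

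Altogether $\P(|\bar h|\ge2r+b)\le Ce^{-\lambda r/4}$. Taking the largest admissible $\lambda$ bounds this by $C\exp(-c\min(r,r^{3/2}t^{-1/2}))$, and the moment bound follows.
\end{proof}

\subsection{Compactness of the rescaled flows}

Until Section \ref{s:strassen} we fix any sequence of pairs $(T,L)$ with $L\to\infty$ and $L\le\sqrt T$, and define $S^T$ and $B^T$ using \eqref{scales}. Note that $\e Y=L$, that $\e\le CT^{-1/6}$, and that $B^T$ has variance $1/L$ per unit length. The \emph{rate} of a sequence of events is
\[
\rate(A):=-\limsup L^{-1}\log\P(A).
\]
The rate of a finite union is the minimum of the rates.

For $m>0$, let $\cD_m$ be the set of real functions $D$ on chords such that
\begin{equation}\label{Dm}
|D(u)-d(u)|\le m\tau^{1/3},\qquad D(p;q)=\max_z\big[D(p;r,z)+D(r,z;q)\big]\quad(s<r<t).
\end{equation}
Put $\cD=\bigcup_m\cD_m$. We identify $D$ with the flow $S^D_{s,t}f(y)=\sup_x[f(x)+D(s,x;t,y)]$. Let $(f_k)$ enumerate the continuous piecewise affine functions with finitely many pieces and rational coefficients, each repeated infinitely often. Set
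\[
\dist(S,S'):=\sum_{k\ge1}2^{-k}\Big(1\wedge\sup_{0\le s\le t\le k,\ |x|\le k}|S_{s,t}f_k(x)-S'_{s,t}f_k(x)|\Big).
\]
If $f_k$ is too steep for $S^Tf_k$ to be defined, the bracket is read as $1$. By Lemma \ref{basic}, each $\cD_m$ is compact for this distance, and convergence to a point of $\cD$ is the convergence defined in the introduction.

\begin{prop}\label{tight}
There is $C_0$ such that $\rate\big(\dist(S^T,\cD_{C_0M^{2/3}})\ge\eta\big)\ge M$ for all $M,\eta>0$.
\end{prop}

The proof uses the rescaled stationary solutions $G^{T,a}(t,\cdot):=S^T_{0,t}(B^T+a\,\cdot)$, $a\in\Q$, as barriers for all other solutions. We first isolate the deterministic part. Write $|G|_k:=\sup_{t\le k,\,z\in\R}|G(t,z)|/(1+|z|)$.

\begin{lem}\label{determ}
Let $T_n\to\infty$, and let $(S^n,G^{n,a})$ be realizations of $(S^{T_n},G^{T_n,a})$ for which (H1) and (H2) hold. Suppose that $|G^{n,a}-G^a|_k\to0$ for all $a\in\Q$ and $k\in\N$, where the $G^a$ are continuous and satisfy, for $s\le t$,
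\begin{equation}\label{holder}
\big|G^a(q)-G^a(p)-a(y-x)-\tfrac12a^2\tau\big|\le m^{3/4}|y-x+a\tau|^{1/2}+m\tau^{1/3}.
\end{equation}
Then a subsequence of $S^n$ converges to some $D\in\cD_{Cm}$, where $C$ is an absolute constant.
\end{lem}

\begin{proof}
The flow $S^n$ satisfies \eqref{max} with error $b_n=b/Y\to0$. Write $G^{n,c}_p:=G^{n,c}-G^{n,c}(p)$.

\emph{Step 1: regularized metrics.} Fix $a\in\N$. Call $f$ \emph{$a$-regular at time $s$} if $G^{n,a}(s,\cdot)-f$ and $f-G^{n,-a}(s,\cdot)$ are nondecreasing. By (H2b), the flow preserves this property, and $G^{n,c}(s,\cdot)$ has it for $|c|\le a$. The function
\[
K^{n,a}_p:=\min_\pm G^{n,\pm a}_p(s,\cdot)
\]
is $a$-regular, equals $G_p^{n,a}(s,\cdot)$ to the left of $x$, and is nonincreasing in $a$. Every $a$-regular $f$ satisfies
\[
K^{n,a}_p\le f-f(x)\le\max_\pm G^{n,\pm a}_p(s,\cdot).
\]
Define $E^n_a(p;q):=S^n_{s,t}K_p^{n,a}(y)$ for $s\le t$. Applying the flow to the last display shows that every $a$-regular solution $H$ satisfies
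\begin{equation}\label{sandwich}
E^n_a(p;q)\le H(q)-H(p)\le\max_\pm G^{n,\pm a}_p(q)+b_n .
\end{equation}
Taking $H=G^{n,c}$, and then $H=E^n_a(p_0;\cdot)$ with $p_0$ no later than $p$, gives
\begin{equation}\label{tri}
E^n_a(p;q)\le G^{n,c}_p(q)\quad(|c|\le a),\qquad E^n_a(p_0;q)\ge E^n_a(p_0;p)+E^n_a(p;q).
\end{equation}

\emph{Step 2: equicontinuity.} We claim that $E^n_a(p;q)\to0$ as $n\to\infty$ and $|q-p|\to0$, locally uniformly in $p$. The upper bound is in \eqref{tri}. For the lower bound let $H=E^n_a(p;\cdot)$, $p'=(s,x+\eta)$ and $c>a$. At time $s$ we have $G^{n,a}_{p'}\le H-H(p')$ to the left of $p'$, and $G^{n,a}_{p'}\le G^{n,c}_{p'}$ to the right. Hence at all later points
\[
G^{n,a}_{p'}(q)\le\max\big(H(q)-H(p'),\,G^{n,c}_{p'}(q)\big)+b_n .
\]
By \eqref{holder} we can choose $c$ so large that $G^{n,c}_{p'}(q)<G^{n,a}_{p'}(q)-1$ for $q$ near $p$ and $n$ large. Then
\[
H(q)\ge H(p')+G^{n,a}_{p'}(q)-b_n=G^{n,-a}_p(p')+G^{n,a}_{p'}(q)-b_n .
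\]
The right side is small when $\eta$ is small, which proves the claim.

With \eqref{sandwich}, the claim gives asymptotic equicontinuity of $E^n_a$ in $q$. For the first variable let $p'=(s',x')$ with $s\le s'\le t$. The first part of \eqref{tri} gives $E^n_a(p;s',\cdot)\le K^{n,a}_{p'}+\max_\pm G_p^{n,\pm a}(p')$. Together with the second part this shows
\[
E^n_a(p;p')\le E^n_a(p;q)-E^n_a(p';q)\le\max_\pm G_p^{n,\pm a}(p').
\]
So along a subsequence, for every $a$, $E^n_a$ converges locally uniformly on $\{s\le t\}$ to a continuous function $E_a$.

Let $D:=\inf_aE_a$, a decreasing limit. It is upper semicontinuous and satisfies the reverse triangle inequality. For $s=t$ it equals $0$ if $x=y$ and $-\infty$ otherwise. For $s<t$, let $c\to-(y-x)/\tau$ in \eqref{tri} and \eqref{holder} to obtain
\begin{equation}\label{Dup}
D(u)\le d(u)+m\tau^{1/3}.
\end{equation}

\emph{Step 3: the variational formula.} Let $f_n\to f$ locally uniformly with $|f_n(z)|\le R(1+|z|)$, and let $(s_n,t_n,y_n)\to(s,t,y)$ with $s_n\le t_n$. We show that
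\begin{equation}\label{var}
S^n_{s_n,t_n}f_n(y_n)\to\sup_z\,[f(z)+D(s,z;q)].
\end{equation}
Fix $z$ and $\eta>0$. By \eqref{holder},
\[
K^{n,a}_{(s_n,z)}(z')\le-a|z'-z|+m^{3/4}|z'-z|^{1/2}+o(1)(1+|z'|).
\]
So for large $a$, and then large $n$, we have $f_n\ge f(z)-\eta+K^{n,a}_{(s_n,z)}$ on $\R$. This proves the lower bound in \eqref{var}.

For the upper bound fix $N$ and an integer $c\ge R+2$. There is $A$ such that $f_n\le\max_\pm G^{n,\pm c}(s_n,\cdot)-N$ outside $[-A,A]$ for large $n$. For each $a$ there are finitely many $z_i\in[-A,A]$ such that $f_n\le\max_i[f(z_i)+\eta+K^{n,a}_{(s_n,z_i)}]$ on $[-A,A]$ for large $n$. By \eqref{max}, the upper limit in \eqref{var} is at most
\[
\max\Big(\eta+\max_{|z|\le A}[f(z)+E_a(s,z;q)],\ \max_\pm G^{\pm c}(q)-N\Big).
\]
Maxima over a compact set pass to decreasing limits of upper semicontinuous functions. Letting $a\to\infty$, $\eta\to0$ and $N\to\infty$ proves \eqref{var}. By \eqref{Dup} the supremum is attained.

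\emph{Step 4: the lower bound on $D$.} Fix $q'=(t',y')$, a time $r=t'-\tau'<t'$, and a target $z_0$. Choose $c\in\Q$ with $|y'+c\tau'-z_0|\le m^{1/2}\tau'^{2/3}$. By \eqref{var} with $f_n=G^{n,c}(r,\cdot)$, some $z$ satisfies $D(r,z;q')=G^c(q')-G^c(r,z)$. Write $|y'+c\tau'-z|=\omega m^{1/2}\tau'^{2/3}$. Then \eqref{holder} gives
\[
D(r,z;q')-d(r,z;q')\ge m\tau'^{1/3}\big(\tfrac12\omega^2-\omega^{1/2}-1\big).
\]
Comparison with \eqref{Dup} forces $\omega\le3$. We have found $z$ with
\[
|z-z_0|\le4m^{1/2}\tau'^{2/3},\qquad D(r,z;q')\ge d(r,z;q')-2m\tau'^{1/3}.
\]

Now fix a chord $(p;q)$. Start from $q_0=q$ and apply this repeatedly, at the times $s+2^{-k}\tau$ and with targets on the segment from $p$ to $q$. We obtain points $q_k\to p$ whose displacements $w_k$ from the segment obey $|w_k|\le4m^{1/2}(2^{-k}\tau)^{2/3}$. Expanding the squares,
\[
\sum_{k\ge1}d(q_k;q_{k-1})=d(p;q)-\sum_{k\ge1}\frac{(w_k-w_{k-1})^2}{2^{1-k}\tau}\ge d(p;q)-Cm\tau^{1/3}.
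\]
The reverse triangle inequality and upper semicontinuity give $D(p;q)\ge d(p;q)-Cm\tau^{1/3}$.

\emph{Step 5: composition.} Apply \eqref{var} with $f_n=E^n_a(p;r,\cdot)$, which has linear growth because it is $a$-regular. We get $E_a(p;q)=\max_z[E_a(p;r,z)+D(r,z;q)]$. The maximizers stay bounded as $a\to\infty$, by \eqref{Dup} and $D\le E_a\le E_1$. Letting $a\to\infty$ gives the composition law. Thus $D\in\cD_{Cm}$, and \eqref{var} says that $S^n\to D$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tight}]
Take $\ell=ML$ and fix $a\in\Q$. We have $Tv(\e a)/Y\to a^2/2$ and $Tv'(\e a)/X\to a$. By stationarity and Lemma \ref{mom}, for large $T$ and $s\le t$ in $T^{-1}\T$,
\begin{multline}\label{resc}
\big\|G^{T,a}(q)-G^{T,a}(p)-a(y-x)-(\tfrac12a^2+o(1))\tau\big\|_\ell\\
\le C\big(M^{1/2}|y-x+(a+o(1))\tau|^{1/2}+M^{2/3}\tau^{1/3}+M\e\big).
\end{multline}
Here $C$ does not depend on $a$ or $M$, and the $o(1)$ terms are deterministic and do not depend on $p,q$. Recall that $\P(|Z|>e\|Z\|_\ell)\le e^{-\ell}$. Hence, with $m=C'M^{2/3}$ for a suitable $C'$, the event that $G^{T,a}$ violates \eqref{holder} by more than a fixed amount at a fixed pair $p,q$ has rate at least $M$.

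Next fix $k$, and let constants depend on $a,k,M$. Let $\hat G$ be the linear interpolation in time of $G^{T,a}(t,z)-az$ between the times $T^{-1}\N_0$. Since $\e\le CT^{-1/6}$, \eqref{resc} gives
\[
\|\hat G(q)-\hat G(p)\|_\ell\le C(|y-x|^{1/2}+\tau^{1/6})\qquad(s\le t\le k).
\]
Kolmogorov's criterion, whose constants are uniform for large $\ell$, bounds the $L^\ell$ norm of $\|\hat G\|_{C^{1/7}([0,k]\times[j,j+1])}$ by $C(1+|j|)^{1/2}$. Summing $\ell$-th powers over $j\in\mathbb Z$ gives
\[
\Big\|\sup_j(1+|j|)^{-3/4}\|\hat G\|_{C^{1/7}([0,k]\times[j,j+1])}\Big\|_\ell\le C .
\]
So there is a set $Q_{a,k}$, compact for $|\cdot|_k$, with $\rate(\hat G\notin Q_{a,k})\ge M$.

By (H5) and stationarity, the oscillation of $h^{\e a}$ on a unit square has a uniformly bounded exponential moment. A union bound over the squares gives
\[
\P\big(|G^{T,a}-az-\hat G|_k>\eta'\big)\le CTXe^{-c\eta'Y}
\]
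for each fixed $\eta'>0$ and large $T$. This event has infinite rate, because $Y\ge cT^{1/3}$ and $Y/L\to\infty$.

Let $\Omega_j$ be the event that the following holds for the first $j$ rationals $a$: inequality \eqref{holder} is true for $G^{T,a}$ up to $1/j$ at the first $j$ rational pairs, and $G^{T,a}-az$ is within $1/j$ of $Q_{a,k}$ for all $k\le j$. Then $\rate(\Omega_j^c)\ge M$. For some $j$, the event $\Omega_j$ implies $\dist(S^T,\cD_{Cm})<\eta$ for all large $T$. Otherwise we could choose $T_j\to\infty$ and realizations in $\Omega_j$ at distance at least $\eta$ from $\cD_{Cm}$, and a subsequence of these would contradict Lemma \ref{determ}.
\end{proof}

\subsection{Cone solutions}

For a chord $u$ and $R>0$, put
\[
V_R(u):=S^T_{s,t}(-R|\cdot-x|)(y),\qquad D^R(u):=S^D_{s,t}(-R|\cdot-x|)(y).
\]
By Lemma \ref{basic}, $D^R\downarrow D$ as $R\to\infty$. The variables $V_R(u)$ will stand in for point-to-point passage times. Recovering their exponential moments from the stationary model follows the spirit of \cite{GS}.

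\begin{prop}\label{onept}
There is $c_1>0$ such that for every chord $u$ and $r>0$,
\begin{align}
\lim L^{-1}\log\P\big(V_R(u)\ge d(u)+\tau r\big)&=-c_*\tau r^{3/2}&&\text{if }R>|y-x|/\tau+\sqrt{2r},\label{uptail}\\
\rate\big(V_R(u)\le d(u)-\tau r\big)&\ge c_1\tau r^{3/2}&&\text{for all }R>0.\label{lowtail}
\end{align}
\end{prop}

\begin{proof}
If $D\in\cD_m$ with $m<r\tau^{2/3}$, then $D^R(u)\ge d(u)-m\tau^{1/3}>d(u)-\tau r$. So \eqref{lowtail} follows from Proposition \ref{tight} and Lemma \ref{basic}, with $c_1=C_0^{-3/2}$.

For \eqref{uptail} we may take $x=0$. Put $a=-y/\tau$. We claim that for $0<\lambda<2(R-|a|)$,
\begin{equation}\label{mgf}
\lim L^{-1}\log\E e^{L\lambda V_R(u)}=\Lambda(\lambda):=\lambda d(u)+\frac{\tau\lambda^3}{24}.
\end{equation}
Let $\phi(z)=B^T(z)+az-\lambda|z|/2$. In rescaled variables, Lemma \ref{ejs} reads
\begin{equation}\label{ejs2}
L^{-1}\log\E e^{L\lambda S^T_{s,t}\phi(y)}\to\int_{a-\lambda/2}^{a+\lambda/2}\big(cy+\tfrac12c^2\tau\big)dc=\Lambda(\lambda).
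\end{equation}
For each $\eta>0$, the event $\{\phi\ge-R|\cdot|-\eta\}$ is independent of $\xi$ and has probability tending to one. This gives the upper bound in \eqref{mgf}.

For the lower bound we cover $\phi$ by three profiles. On $[-\eta,\eta]$ we have $\phi\le\phi_0$, where
\[
\phi_0:=\max_{[-\eta,\eta]}\phi+R\eta-R|\cdot| .
\]
By independence and the reflection principle, $\E e^{L\lambda S^T_{s,t}\phi_0(y)}\le e^{L(C\eta+o(1))}\E e^{L\lambda V_R(u)}$. On $[\eta,\infty)$ we have $\phi\le\phi_+$, where
\[
\phi_+(z):=\phi(\eta)+B_+(z-\eta)+(a+\eta/\tau)(z-\eta)-\lambda|z-\eta|/2 .
\]
Here $B_+=B^T(\eta+\cdot)-B^T(\eta)$ on the positive half-line, and $B_+$ is an independent Brownian motion of the same variance on the negative half-line. The variable $\phi(\eta)$ is independent of $B_+$, and $\E e^{L\lambda\phi(\eta)}=e^{L\lambda a\eta}$. Applying \eqref{ejs2} to the chord $(s,\eta;q)$ gives
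\[
L^{-1}\log\E e^{L\lambda S^T_{s,t}\phi_+(y)}\to\lambda a\eta+\lambda d(s,\eta;q)+\frac{\tau\lambda^3}{24}=\Lambda(\lambda)-\frac{\lambda\eta^2}{2\tau}.
\]
The mirror construction gives a profile $\phi_-$ that dominates $\phi$ on $(-\infty,-\eta]$ and has the same limit. By \eqref{max}, $e^{L\lambda S^T_{s,t}\phi(y)}$ is at most $e^{o(L)}$ times the sum of the three corresponding terms. The terms from $\phi_\pm$ are exponentially smaller than \eqref{ejs2}. So the lower limit in \eqref{mgf} is at least $\Lambda(\lambda)-C\eta$, and \eqref{mgf} follows.

Now $\Lambda'(\lambda)=d(u)+\tau r$ at $\lambda=\sqrt{8r}$, and there $\lambda\Lambda'-\Lambda=\tau\lambda^3/12=c_*\tau r^{3/2}$. Chernoff's bound gives the upper bound in \eqref{uptail}. Since $\Lambda$ is smooth and strictly convex, exponential tilting as in the G\"artner--Ellis theorem \cite[Section 2.3]{DZ} gives the lower bound.
\end{proof}

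Call a path \emph{tame} if $|\gamma(t)-\gamma(s)|=o(|t-s|^{1/2})$ uniformly as $|t-s|\to0$. Paths in $H^1$ and $\frac23$-H\"older paths are tame. A \emph{network} is a finite family of tame paths with pairwise disjoint graphs. A \emph{partition} $P$ of a network is a partition of the domain of each path. We identify $P$ with the set of chords $(s,\gamma(s);t,\gamma(t))$ joining consecutive partition times, and write $|P|$ for its mesh.

\begin{lem}\label{indep}
Fix a network and $M>0$. For every partition $P$ of small enough mesh and every $R$, there are independent random variables $V'_R(u)$, $u\in P$, such that $V'_R(u)$ has the law of $V_R(u)$ and
\[
\rate\big(|V_R(u)-V_R'(u)|>\eta'\big)\ge M\qquad\text{for all }u\in P,\ \eta'>0 .
\]
\end{lem}

\begin{proof}
Choose $\eta>0$ so that, for all fine partitions, the boxes $(s,t]\times[x-\eta,x+\eta]$, $u\in P$, are disjoint. For each $u$, keep the noise in the corresponding unscaled box and resample it outside, independently for different $u$. Let $S'$ be the resulting rescaled flow and $V'_R(u)$ its cone value. These variables are independent and have the required laws.

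Let $m=C_0M^{2/3}$, $f=-R|\cdot-x|$ and $k=-3+8|\cdot-x|/\eta$. By tameness we may assume $d(u)\ge-1$, so that $|y-x|\le\sqrt{2\tau}$. For $D\in\cD_m$ and $s\le t'\le t$,
\begin{gather*}
S^D_{s,t'}f\le m\tau^{1/3},\qquad S^D_{s,t'}k\ge k-m\tau^{1/3},\\
S^D_{s,t}f(y)\ge-1-m\tau^{1/3},\qquad S^D_{s,t}k(y)\le k(y)+32\tau/\eta^2+m\tau^{1/3}.
\end{gather*}
Take $\tau$ small in terms of $m$ and $\eta$ only, and apply Proposition \ref{tight} to both $S^T$ and $S'$. Outside an event of rate at least $M$ we get
\[
S^T_{s,t'}f(z)<S'_{s,t'}k(z)\quad\text{for }\eta/2\le|z-x|\le\eta,\ s\le t'\le t,\qquad S'_{s,t}k(y)<S^T_{s,t}f(y)-1 .
\]
By the first inequality and (H3) with $g=f$,
\[
S^T_{s,t}f(y)\le\max\big(S'_{s,t}f(y),S'_{s,t}k(y)\big)+b/Y .
\]
By the second inequality, $V_R(u)\le V'_R(u)+b/Y$ for large $T$. The reverse bound is symmetric.
\end{proof}

\subsection{Large deviations of the flow}

\begin{thm}\label{ldp}
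Let $L\to\infty$ with $L\le\sqrt T$. For each $r\ge0$ the set $\cK_r:=\{D_\rho:I(\rho)\le r\}$ is a compact subset of some $\cD_m$. For every $\eta>0$ and every forcing $\rho$ of finite cost,
\[
\rate\big(\dist(S^T,\cK_r)\ge\eta\big)>r,\qquad \liminf L^{-1}\log\P\big(\dist(S^T,D_\rho)<\eta\big)\ge-I(\rho).
\]
\end{thm}

\begin{proof}
For $D\in\cD$ define the local rate
\[
J(D):=\lim_{\eta\downarrow0}\rate\big(\dist(S^T,D)<\eta\big).
\]
It is lower semicontinuous. By Proposition \ref{tight}, each sublevel set of $J$ lies in some $\cD_m$, and so it is compact. A finite covering argument gives, for compact $\cA\subset\cD_m$,
\begin{equation}\label{cover}
\lim_{\eta\downarrow0}\rate\big(\dist(S^T,\cA)<\eta\big)\ge\min_{\cA}J .
\end{equation}

\emph{Step 1: metrics of finite local rate.} Put
\[
\Theta(D,u):=\tau^{-1/2}\big(c_*(D(u)-d(u))_+^{3/2}+c_1(d(u)-D(u))_+^{3/2}\big).
\]
Suppose $J(D)<M<\infty$. Fix a network and a partition $P$ that is fine enough for Lemma \ref{indep}. Discard the chords with $D(u)=d(u)$. For the others choose $0<r_u<|D(u)-d(u)|/\tau$. If $R$ is large and $S^T$ is close enough to $D$, then each $V_R(u)-d(u)$ has the sign of $D(u)-d(u)$, and its absolute value exceeds $\tau r_u$ by a fixed margin. Apply Lemma \ref{indep} and Proposition \ref{onept}, and let $r_u$ increase to its upper limit. We obtain $J(D)\ge\min(M,\sum_{u\in P}\Theta(D,u))$. Hence, for every network,
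\begin{equation}\label{netbound}
\limsup_{|P|\to0}\sum_{u\in P}\Theta(D,u)\le J(D).
\end{equation}
By Proposition \ref{repr}(a), $D=D_\rho$ for a forcing with $I(\rho)\le J(D)$.

\emph{Step 2: planting.} Let $\rho$ be a forcing of finite cost. Put $M=I(\rho)+1$ and $m=C_0M^{2/3}$. The part of each carrying graph that lies off the earlier ones is relatively open, so up to a null set of times it is a countable union of disjoint closed arcs. We may thus assume that $\rho$ is carried by $H^1$ paths $\pi_1,\pi_2,\dots$ with disjoint graphs.

Let $P_k$ be a partition of the network $\{\pi_1,\dots,\pi_k\}$, of mesh at most $1/k$ and fine enough for Lemma \ref{indep}. For $u\in P_k$ let $\bar\rho_u$ be the time average of $\rho$ over the corresponding piece of path. Jensen's inequality gives $c_*\sum_u\tau\bar\rho_u^{3/2}\le I(\rho)$. Set
\[
\cA_k:=\{D\in\cD_m: D(u)\ge d(u)+\tau\bar\rho_u\text{ for all }u\in P_k\}.
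\]
Apply \eqref{uptail} to the independent variables $V'_R(u)$, with $r=\bar\rho_u+\eta'$ and $\eta'\downarrow0$. Since $M>I(\rho)$, for large $R$ the event
\[
\{V_R(u)\ge d(u)+\tau\bar\rho_u\text{ for all }u\in P_k\}
\]
has probability at least $e^{-L(I(\rho)+o(1))}$. By Proposition \ref{tight}, the same holds after we intersect it with the event that $S^T$ lies in any fixed neighborhood of $\cD_m$. The compact sets obtained by replacing $D(u)$ with $D^R(u)$ in the definition of $\cA_k$ decrease to $\cA_k$ as $R\to\infty$. Therefore
\begin{equation}\label{plant}
\liminf L^{-1}\log\P\big(\dist(S^T,\cA_k)<\eta\big)\ge-I(\rho)\qquad\text{for all }\eta>0 .
\end{equation}
By \eqref{cover}, $\cA_k$ contains a point with $J\le I(\rho)$.

\emph{Step 3: the planted metric is $D_\rho$.} Suppose that $D_k\in\cA_k$, $J(D_k)\le I(\rho)$ and $D_k\to D$ along a subsequence. Then $J(D)\le I(\rho)$. Summing the inequalities that define $\cA_k$ and passing to the limit gives, for all $j$ and $s<t$ in the domain of $\pi_j$,
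\[
D(s,\pi_j(s);t,\pi_j(t))\ge\int_s^t\big(\rho(r,\pi_j(r))-\tfrac12\dot\pi_j(r)^2\big)dr .
\]
By \eqref{netbound} and Proposition \ref{repr}(b), $D=D_\rho$.

This has two consequences. First, $D_\rho\in\cD_m$ and $J(D_\rho)\le I(\rho)$. With Step 1 we get $\cK_r=\{J\le r\}$, which is compact. Second, given $\eta>0$, for large $k$ the minimum of $J$ over the compact set $\{D\in\cA_k:\dist(D,D_\rho)\ge\eta/2\}$ exceeds $I(\rho)$. By \eqref{cover}, a small neighborhood of this set contributes negligibly to \eqref{plant}. This proves the lower bound of the theorem.

For the upper bound take $M>r$ and $m=C_0M^{2/3}$. The minimum of $J$ over the compact set $\{D\in\cD_m:\dist(D,\cK_r)\ge\eta/2\}$ exceeds $r$. Now apply \eqref{cover} and Proposition \ref{tight}.
\end{proof}

\subsection{Strassen law for growth models}\label{s:strassen}

From now on $L=\log\log T$.

\begin{proof}[Proof of Theorem \ref{main}]
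By Schilder's theorem, $B^T$ satisfies a large deviation principle in $C(\R)$ at speed $L$ with good rate function $\frac12\int\dot g^2$. It is independent of $S^T$, so local rates add. Thus both bounds of Theorem \ref{ldp} hold for the pair $(B^T,S^T)$, with cost $\frac12\int\dot g^2+I(\rho)$. Let $\cK$ be the compact set of pairs of cost at most one.

Along $T_k=2^k$ we have $L=\log k+O(1)$. The upper bound and the Borel--Cantelli lemma show that the distance from $(B^{T_k},S^{T_k})$ to $\cK$ tends to zero almost surely. Given any sequence $T\to\infty$, write $T=\alpha_TT_k$ with $\alpha_T\in[1,2]$. Pass to a subsequence along which $\alpha_T\to\alpha$ and $(B^{T_k},S^{T_k})\to(g,S^\rho)\in\cK$. The pair at scale $T$ is obtained from the pair at scale $T_k$ by dilating time, space and height by factors that tend to $\alpha$, $\alpha^{2/3}$ and $\alpha^{1/3}$. It therefore converges to the pair associated with
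\[
\alpha^{-1/3}g(\alpha^{2/3}x),\qquad \alpha^{2/3}\rho(\alpha t,\alpha^{2/3}x).
\]
This transformation preserves the cost. We have proved relative compactness, and that all cluster points lie in $\cK$.

Conversely, fix $(g,\rho)$ of cost less than one and an integer $A\ge2$. Let $T_k=(2A^3)^k$. Let $\Omega_k$ be the event that the following two conditions hold.
\begin{itemize}
\item The increments of $B^{T_k}$ and $g$ differ by at most $1/A$ within $[1/A,A]$ and within $[-A,-1/A]$.
\item $|S^{T_k}_{s,t}f_j(x)-S^\rho_{s,t}f_j(x)|\le1/A$ for $j\le A$, $1/A\le s\le t\le A$ and $|x|\le A$.
\end{itemize}
These events use disjoint portions of $dB$ and $\xi$, so they are independent. The lower bound gives $\sum_k\P(\Omega_k)=\infty$. Hence almost surely some cluster point satisfies both conditions. Let $A\to\infty$. The cluster set is a closed subset of $\cK$, and elements of $\cK$ are continuous at $x=0$ and at $s=0$. So $(g,S^\rho)$ is almost surely a cluster point.

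By H\"older's inequality, $0\le D_\rho-D_{c\rho}\le(1-c)(I(\rho)/c_*)^{2/3}\tau^{1/3}$ for $0<c<1$. So pairs of cost less than one are dense in $\cK$. Taking a countable dense family of them completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{data}]
We have $H_T(t,\cdot)=S^T_{0,t}f_T$ with $f_T=Y^{-1}h_0(X\,\cdot)$, and $Y=\sqrt{XL}$. In case (1), $|f_T(x)|\le o(1)(1+|x|)$. In case (2), $f_T=B^T$, and the classical law of the iterated logarithm gives $|B^T(x)|\le C(1+|x|)$ for large $T$. Both cases thus follow from Theorem \ref{main}.

In case (3) it suffices to show that $S^{T_n}\to S^\rho$ implies $H_{T_n}\to D(0,0;\cdot)$, where $D=D_\rho$. For every $R$ we have $f_T\le o(1)-R|\cdot|$. This gives the upper bound, since $D^R\downarrow D$ locally uniformly.

For the lower bound we use the following observation. If $H_{T_n}(s,\cdot)\ge c_n$ on a fixed interval $[-\eta,\eta]$, then locally uniformly in $t>s$ and $y$,
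\begin{equation}\label{window}
H_{T_n}(t,y)\ge c_n+D(s,0;t,y)-o(1).
\end{equation}
Indeed, $-R|\cdot|\le\max(H_{T_n}(s,\cdot)-c_n,\,-R\eta)$. Apply \eqref{max}. For large $R$ the term $S^{T_n}_{s,t}0-R\eta$ is smaller than $D(s,0;t,y)-1$, so it can be dropped.

Let $N(T)$ be the negative part of $\min_{|x|\le1}H_T(1,x)$, a locally bounded function of $T$. The height and space units at scale $T/2$ are asymptotically $2^{-1/3}$ and $2^{-2/3}$ times those at scale $T$. So $H_T(\frac12,\cdot)\ge-0.9N(T/2)$ on $[-\frac12,\frac12]$ for large $T$. Every sequence of scales has a subsequence to which \eqref{window} applies, and every limit satisfies $D\ge d$. Consequently
\[
N(T)\le0.9N(T/2)+2\qquad\text{for all large }T,
\]
and so $\limsup N(T)\le20$. Rescaling again, for fixed $s>0$ and large $T$ we have $H_T(s,\cdot)\ge-21s^{1/3}$ on $[-s^{2/3}/2,s^{2/3}/2]$. Apply \eqref{window} and let $s\downarrow0$. This proves (3).

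It remains to compute the constants. In cases (1) and (3), H\"older's inequality bounds every limit of $H_T(1,0)$ by $c_*^{-2/3}=(9/32)^{1/3}$. Equality holds for a constant forcing on $[0,1]\times\{0\}$. In case (2), for every $\lambda>0$,
\[
\lambda g(z)\le\tfrac12\textstyle\int\dot g^2+\tfrac12\lambda^2|z|,\qquad \lambda D_\rho(0,z;1,0)\le I(\rho)+\tfrac1{24}\lambda^3-\tfrac12\lambda z^2 .
\]
Hence $\lambda S^\rho_{0,1}g(0)\le1+\lambda^3/6$, and $\lambda=3^{1/3}$ gives the bound $(9/8)^{1/3}$. It is attained by $g(z)=\lambda\min(z_+,\lambda/2)$ and $\rho=\lambda^2/8$ on the segment from $(0,\lambda/2)$ to $(1,0)$.
\end{proof}

\section{Examples and applications}\label{s:ex}

\subsection{Strassen law for the KPZ equation}

Let $Z(s,x;t,y)$ be the Green's function of $\partial_tZ=\frac12\partial_y^2Z+Z\xi$, and let $\bar Z$ be $Z$ divided by the heat kernel. We use the following known facts.

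\begin{enumerate}
\item[(Z1)] \cite[Sections 1--3]{AJRS} The field $\bar Z$ has a strictly positive continuous version on $\{s\le t\}$, equal to $1$ at $s=t$. The kernel $Z$ depends only on the noise in $(s,t]\times\R$, is covariant under translations and shears, satisfies the Chapman--Kolmogorov equation, and is totally positive in $(x,y)$. For $r>0$ and $\ell\in\R$, the supremum of $\bar Z^\ell$ over $0\le s\le t\le r$ and $|x|,|y|\le K$ grows at most polynomially in $K$, both in expectation and almost surely.

\item[(Z2)] \cite{BG} The increments of Brownian motion are invariant for $\log Z$. For a deterministic Lipschitz initial height, the solutions of the stochastic heat equation with spatially mollified noise converge to the white noise solution, locally uniformly in probability.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thmkpz}]
Take $\beta=1$, $\delta_0=3$, $\delta=1$ and
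\[
S_{s,t}f(y):=\log\int Z(s,x;t,y)e^{f(x)}dx-v_0(t-s),
\]
with a constant $v_0$ chosen below. The polynomial bounds in (Z1) show that $S$ preserves $\cC$, and (H1) follows from (Z1). Linearity gives (H2a). Total positivity of order two says that the kernel preserves monotone ratios, which is (H2b).

For (H5), bound the integral from above by splitting it into unit intervals and using the Gaussian decay of the heat kernel. Bound it from below by keeping only $|x-y|\le1$. The moment bounds in (Z1) then give (H5) with $\lambda_0=1$.

By (Z2), $\E h^0(t,0)$ is additive in $t$, and by (H5) it is continuous. We choose $v_0$ so that it vanishes. Shear covariance shows that $h^\theta(t,x)$ has the same law, as a process, as $h^0(t,x+\theta t)+\theta x+\theta^2t/2$. So (H4) holds with $v(\theta)=\theta^2/2$.

For (H3), mollify both noises in space at a scale $\eta<w$. Let $W$ be the time integral from $s$ of the mollified noise. By It\^o's formula, a mollified solution equals $e^{W-c_\eta(t'-s)}U$, where $c_\eta$ is a constant and $U$ is a classical solution of
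\[
\partial_{t'}U=\tfrac12e^{-W}\partial_y^2(e^WU).
\]
On $[s,t]\times[x-r,x+r]$ the function $W$ is the same for both noises. So the three functions $U_f,U'_g,U'_k$ solve the same linear parabolic equation there. Pass to an almost surely convergent subsequence in (Z2). If the hypothesis of (H3) holds, then for any $\eta'>0$ and small $\eta$ we have $U_f\le(1+\eta')(U'_g+U'_k)$ on the parabolic boundary. The maximum principle extends this to the rectangle. Letting $\eta\to0$ and then $\eta'\to0$ proves (H3).

For the narrow wedge, $\log Z(0,0;1,\cdot)$ is continuous and at most $C-|\cdot|$, by (Z1). Apply Corollary \ref{data}(3) to the flow restarted at time $1$. The time shift by $1/T$ does not affect the cluster set. In particular $t^{-1}\log Z(0,0;t,0)\to v_0$ almost surely. This limit is $-1/24$ by \cite{ACQ}, which identifies $v_0$.
\end{proof}

The last sentence is the only use of an exact solution in this paper, and it serves only to name the centering constant.

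\subsection{Strassen law for chains of diffusions}

\begin{proof}[Proof of Theorem \ref{thmchain}]
Integrating \eqref{Fcond} from $-\infty$ gives $F'\ge\beta F>0$. So $F(u)\ge F(0)e^{\beta u}$ for $u\ge0$, and the reverse inequality holds for $u\le0$. We study one step $f=h_{n-1}\mapsto h=h_n$, with $W=W_n$. We take $\delta_0=\theta$, so that $f-\theta\,\cdot\in\cC$.

\emph{Comparison.} Put $z=e^{\beta(h-W)}$ and $g=e^{\beta(f-W)}$. Then \eqref{chain} becomes
\begin{equation}\label{ode}
z'=\Phi(g,z):=\beta z\,\Gamma(g/z),\qquad \Gamma(r):=F(\beta^{-1}\log r).
\end{equation}
Condition \eqref{Fcond} says that $\Gamma$ is increasing and convex with $\Gamma(0)=0$. Hence $\Phi$ is increasing in $g$ and nonincreasing in $z$. It is also convex and homogeneous of degree one, and so it is subadditive.

If $z$ is a subsolution and $\tilde z$ a supersolution of \eqref{ode}, it follows that $(z-\tilde z)_+$ is nonincreasing. In particular there is at most one solution with $z(-\infty)=0$. If $z_i$ solves \eqref{ode} with input $g_i$, then $z_1+z_2$ is a supersolution for every input $g\le g_1+g_2$. Comparing from $-\infty$ gives (H2a). Comparing from the left endpoint of an interval, and using induction on $n$, gives (H3) with $w=\sigma^2$.

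Suppose now that $f-\tilde f$ is nondecreasing, and fix $x$. Comparison on $(-\infty,x]$ gives $(h-\tilde h)(x)\le(f-\tilde f)(x)$. Therefore $(h-\tilde h)'(x)=F(f-h)-F(\tilde f-\tilde h)\ge0$, which is (H2b).

\emph{Existence.} Since $W(x)=o(|x|)$, we have $f-W\le\psi+C$, where $\psi(x)=\theta x+\delta'|x|$ for some $\delta'<\theta$. As $\psi'\ge\theta-\delta'>0$ and $F(-\infty)=0$, the function $W+\psi+C'$ is a supersolution for large $C'$.

On the other hand, let $k=h-W$ for any solution on $[x-1,x]$, and let $k_*=\min_{[x-1,x]}(f-W)$. Then $k$ is increasing, and $(e^{\beta(k-k_*)})'\ge\beta F(0)$ while $k\le k_*$. Hence
\begin{equation}\label{lowerchain}
h(x)\ge\min_{[x-1,x]}f-\operatorname{osc}_{[x-1,x]}W-C .
\end{equation}
Start solutions on the supersolution at $x=-A$. They decrease as $A\to\infty$, and by \eqref{lowerchain} they converge to a solution on $\R$. This solution has $z(-\infty)=0$ and satisfies $h-\theta\,\cdot\in\cC$. Property (H1) follows from the construction and uniqueness.

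\emph{Invariance.} This is the Burke argument of \cite{OY,LNS}. Let $f=B+\vartheta\,\cdot$ with $\vartheta$ near $\theta$, and put $a(u)=F(-u)-\vartheta$. Let $u$ be the stationary solution of
\[
du=a(u)\,dx+d(W-B).
\]
It is reversible with marginal $\nu_\vartheta$, and it is independent of $W+B$. By reversibility, $dN:=du+a(u)\,dx$ defines a Brownian motion of variance $2$ whose increments on $(-\infty,0]$ are independent of $u(0)$. The function $h=f+u$ solves \eqref{chain}, and
\[
dh=\vartheta\,dx+\tfrac12d(W+B)+\tfrac12dN .
\]
So $h$ has the increments of a standard Brownian motion with drift $\vartheta$. In particular $h-W\to-\infty$ as $x\to-\infty$, so $h$ is the selected solution. Its increments on $(-\infty,0]$ are independent of $u(0)$. By induction, the variables $h_n(0)-h_{n-1}(0)$ are independent with law $\nu_\vartheta$.

Let $\mu(\vartheta)$ be the mean of $\nu_\vartheta$. Then $\mu'(\theta)=-\sigma^2$ and $\mu''(\theta)=\kappa$. In the moving frame, $v(\zeta)=\mu(\theta+\zeta)-\mu(\theta)+\sigma^2\zeta$, so (H4) holds once we know that $\kappa>0$.

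\emph{Curvature.} Take $\vartheta=\theta$, and let $u$ have law $\nu_\theta$. Integration by parts gives $\E[a(u)\varphi(u)]=-\E\varphi'(u)$ for polynomials $\varphi$. The polynomial
\[
\varphi(u)=(u-\mu)^2-\frac{\kappa}{\sigma^2}(u-\mu)-\sigma^2
\]
is orthogonal to affine functions, has two distinct real roots, and satisfies $\E[a\varphi]=\kappa/\sigma^2$. Let $a_1$ be the affine function that agrees with $a$ at these roots. Since $a$ is strictly convex, $(a-a_1)\varphi>0$ away from the roots. Thus $\kappa/\sigma^2=\E[(a-a_1)\varphi]>0$.

\emph{Integrability.} Take $\delta=\theta/4$ and $\lambda_0=\theta/2$. Iterating \eqref{lowerchain} gives Gaussian bounds on the lower tails in (H5). For the upper tails, \eqref{max} bounds the solutions by the stationary ones with drifts $\vartheta=\theta\pm\delta$. For these, $h_n(0)$ is a sum of independent variables with exponential moments of every order in $(0,\vartheta)$, and $h_n-h_n(0)$ is a Brownian motion with drift. H\"older's inequality gives (H5).
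\end{proof}

\appendix
\section{Directed metrics of finite cost}\label{app}

The results of this appendix are deterministic. They follow the ideas of \cite{DDV}, and we include proofs so that our normalization and hypotheses can be checked directly.

\begin{lem}\label{basic}
\begin{enumerate}
\item The set $\cD_m$ consists of continuous functions and is compact for locally uniform convergence. For $D\in\cD_m$, every chord $u$ is joined by a $\frac23$-H\"older path such that the values of $D$ on the chords of each dyadic partition add up to $D(u)$. We call it a geodesic.

\item Suppose that $D_n\to D$ in $\cD_m$, and that $f_n\to f$ locally uniformly with a common linear bound. Then $S^{D_n}_{s,t}f_n(y)\to S^D_{s,t}f(y)$ locally uniformly on $\{s\le t\}$, and the limit is continuous. Also $D^R\downarrow D$ locally uniformly. The distance $\dist$ induces the topology of $\cD_m$.

\item If $\dist(S^{T_n},D)\to0$ with $D\in\cD$, then $S^{T_n}f_n\to S^Df$ locally uniformly for all $f_n,f$ as in (2).
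\end{enumerate}
\end{lem}

By compactness, (3) is uniform over $\cD_m$: for a fixed Lipschitz $f$ and large $T$, the function $S^Tf$ is close to $S^Df$ on a given compact set whenever $D\in\cD_m$ and $\dist(S^T,D)$ is small.

\begin{proof}
(1) A maximizer $z$ in \eqref{Dm} satisfies $d(p;r,z)+d(r,z;q)\ge d(p;q)-3m\tau^{1/3}$. It therefore lies within $2m^{1/2}\tau^{2/3}$ of the straight segment. Choosing maximizers at successive dyadic midpoints produces the geodesic and its H\"older bound.

For equicontinuity, choose $p_1,q_1$ at times $s+\eta$ and $t-\eta$ with $D(p;q)=D(p;p_1)+D(p_1;q_1)+D(q_1;q)$. These points stay in a bounded set. For $(p';q')$ near $(p;q)$,
\[
D(p';q')-D(p;q)\ge d(p';p_1)-d(p;p_1)+d(q_1;q')-d(q_1;q)-4m(2\eta)^{1/3}.
\]
By symmetry, $\cD_m$ is locally equicontinuous. It is closed because maximizers stay bounded, so it is compact.

(2) A maximizer $x$ for $S^D_{s,t}f(y)$ satisfies $(x-y)^2/(2\tau)\le f(x)-f(y)+2m\tau^{1/3}$. Hence $|x-y|\le C\tau^{1/2}$ locally uniformly. This gives convergence and continuity for $\tau$ bounded away from zero, and shows that $S^{D_n}_{s,t}f_n$ is close to $f$ for small $\tau$. For $f=-R|\cdot-x|$ the maximizers tend to $x$ as $R\to\infty$, so $D^R\downarrow D$, locally uniformly by Dini's theorem. Thus $D\mapsto S^D$ is a continuous injection on a compact space.

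(3) Given $\eta>0$, choose $f^\pm$ in the family $(f_k)$ such that $f^-\le f_n\le f^+$ for large $n$ and $|f^\pm-f|\le\eta$ on $[-1/\eta,1/\eta]$, with a linear bound that does not depend on $\eta$. Use monotonicity, and then (2) as $\eta\to0$.
\end{proof}

\begin{prop}\label{repr}
Let $D\in\cD$ and $r<\infty$. Suppose that $\limsup_{|P|\to0}\sum_{u\in P}\Theta(D,u)\le r$ for every network.
\begin{enumerate}
\item[(a)] There is a forcing $\rho$ with $D=D_\rho$ and $I(\rho)\le r$.
\item[(b)] Let $\rho_0$ be a forcing with $I(\rho_0)\ge r$, carried by $H^1$ paths $\pi_1,\pi_2,\dots$. Suppose that
\[
D(s,\pi_j(s);t,\pi_j(t))\ge\int_s^t\big(\rho_0(\cdot,\pi_j)-\tfrac12\dot\pi_j^2\big)
\]
for all $j$ and all $s<t$ in the domain of $\pi_j$. Then $D=D_{\rho_0}$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: $D\ge d$.} We use many disjoint corridors, as in the lower-tail arguments of \cite{BGHK}. Suppose $D(u)<d(u)$. By continuity there is $\eta>0$ such that $D\le d-\eta$ on all small spatial translates of $u$. The straight segments of $N$ distinct translates form a network. For any partition of one segment, the reverse triangle inequality shows that the deficits $d-D$ of its chords add up to at least $\eta$. By H\"older's inequality this segment contributes at least $c_1\eta^{3/2}\tau^{-1/2}$ to $\sum\Theta$. For large $N$ this contradicts the hypothesis.

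\emph{Step 2: the density along a path.} Let $\gamma$ be tame and $P$ a partition of its domain. Let $\rho_\gamma^P\ge0$ be the step function equal to $(D(u)-d(u))/\tau$ on the time interval of each $u\in P$. Then $\sum_{u\in P}\Theta(D,u)=c_*\int(\rho^P_\gamma)^{3/2}$, so $\rho^P_\gamma$ is bounded in $L^{3/2}$ as $|P|\to0$. For a geodesic and its dyadic partitions, $\sum_P|d(u)|=\int\rho_\gamma^P-\sum_PD(u)$ is therefore bounded. So geodesics belong to $H^1$.

Now let $\gamma\in H^1$. The sum $\sum_{u\in P}D(u)$ decreases under refinement. It converges to its infimum over $P$ as $|P|\to0$, because adding a fixed finite set of times to $P$ alters a bounded number of chords, on each of which $D=o(1)$. The same holds on subintervals, and for $d$ in place of $D$, with limit $-\frac12\int\dot\gamma^2$. So the integrals of $\rho^P_\gamma$ over all intervals converge. It follows that $\rho^P_\gamma$ converges weakly in $L^{3/2}$ to some $\rho_\gamma\ge0$, and
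\begin{equation}\label{length}
\int_s^t\big(\rho_\gamma-\tfrac12\dot\gamma^2\big)=\inf_{P\text{ of }[s,t]}\sum_{u\in P}D(u)\le D(s,\gamma(s);t,\gamma(t)).
\end{equation}
Equality holds for a geodesic on its full domain. By weak lower semicontinuity, every network of $H^1$ paths $\gamma_i$ satisfies
\begin{equation}\label{netcost}
c_*\sum_i\int\rho_{\gamma_i}^{3/2}\le r .
\end{equation}

We also claim that $\rho_\gamma=\rho_\pi$ almost everywhere on the closed set $A=\{\gamma=\pi\}$. Take a fine partition of the common domain. In each of its intervals that meets $A$, add the first and last points of $A$ in that interval. For the resulting partition, $\rho^P_\gamma=\rho^P_\pi$ almost everywhere on $A$. Passing to weak limits proves the claim.

\emph{Step 3: the forcing.} Let $\gamma_1,\gamma_2,\dots$ be a list of $H^1$ paths containing a geodesic for each rational chord, and in case (b) also every $\pi_j$. On the part of the graph of $\gamma_i$ that lies off the earlier graphs, set $\rho(t,\gamma_i(t))=\rho_{\gamma_i}(t)$. Set $\rho=0$ off all the graphs. These parts are disjoint and relatively open, so they are exhausted by networks of closed arcs. By \eqref{netcost}, $I(\rho)\le r$.

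By the claim in Step 2, every $H^1$ path satisfies $\rho(t,\gamma(t))\le\rho_\gamma(t)$ for almost every $t$, with equality for paths in the list. So \eqref{length} gives $D_\rho\le D$, with equality on rational chords. For a general chord use
\[
D_\rho(p;q)\ge d(p;p')+D(p';q')+d(q';q),
\]
and let rational points $p',q'$ approach $p,q$ from inside the time interval with bounded slopes. This proves (a).

In case (b), the hypothesis and \eqref{length} give $\rho_{\pi_j}\ge\rho_0(\cdot,\pi_j)$ almost everywhere. Hence $\rho\ge\rho_0$ outside a null set of times. Since $I(\rho)\le r\le I(\rho_0)$, the two forcings agree outside a null set of times, and $D=D_{\rho_0}$.
\end{proof}

\end{document}
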